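\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{esint}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textit{#1.}\ }

\title{The exact uniqueness region for the Vlasov--Navier--Stokes system}
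\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension $d\ge3$, all the spaces $L^p_tL^q_x$ in which a smooth solution of the Vlasov--Navier--Stokes system on $\TT^d\times\RR^d$ is unique among weak solutions. Uniqueness holds if and only if $\frac1p+\frac1q\le\frac12$ and $\frac1p+\frac3q\le1$. The threshold was previously known for $q=\infty$. In particular, every smooth datum generates infinitely many weak solutions with velocity in $C_tL^q\cap L^r_{t,x}\cap L^2_tH^s$, for any given $q<3$, $r<4$ and $s<1$. This appears to be new also for the Navier--Stokes equations. The solutions are trees of thin tubes, in which each tube is created and stabilized by the stress of smaller ones. The cross-section of a tube is a planar Navier--Stokes flow whose energy survives for a time superpolynomial in its Reynolds number. We build this flow from three rings of vortices and a family of dipoles that shuttle between them.
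\end{abstract}

\section{Introduction}

\subsection{The Vlasov--Navier--Stokes system}

A thin spray in a viscous incompressible fluid is modelled by the Vlasov--Navier--Stokes system (VNS)
\begin{equation}\label{eq:VNS}
\left\{
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\D_v\big[(u-v)f\big]=0,\\
&\partial_tu-\Delta u+\D(u\otimes u)+\nabla P=F[f,u]:=\int_{\RR^d}(v-u)f\dd v,\qquad\D u=0 .
\end{aligned}\right.
\end{equation}
Here $x\in\TT^d$, $v\in\RR^d$, $u$ is the velocity of the fluid and $f\ge0$ is the distribution of the particles. The case $f=0$ gives the Navier--Stokes equations. We use the weak solutions of Li \cite{Li26}, for which $u\in L^2_{t,x}\cap L^1_tL^\infty$ and $f$ is bounded with bounded velocity support (Definition~\ref{def:weak}).

Li proved that, for smooth data and $d\ge2$, weak solutions are unique in $L^2_tL^\infty$ and nonunique in $L^p_tL^\infty\cap L^1_tW^{1,q}$ for $p<2$, $q<\infty$ \cite[Theorems~1.1 and~1.2]{Li26}. This locates one point on the boundary of the set of exponents for which $L^p_tL^q$ is a uniqueness class. We find the whole boundary when $d\ge3$.

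\subsection{Nonuniqueness and the supply of energy}

For the Navier--Stokes equations, nonuniqueness from smooth data was first proved by Buckmaster and Vicol \cite{BV19}, in $C_tH^s$ for a small $s>0$. Cheskidov and Luo reached $L^p_tL^\infty$, $p<2$ \cite{CL22}, and, in two dimensions, $C_tL^q$, $q<2$ \cite{CL23}. The scheme of \cite{CL22} underlies \cite{Li26}. Cheskidov, Dai and Palasek \cite{CDP25}, developing the viscous cascade of \cite{CP25}, obtained $L^{2,\infty}_tL^\infty\cap L^2_tL^q$ for all $q<\infty$. To our knowledge, no construction from smooth data reaches $L^3_{t,x}$ or $L^2_tH^{1/2}$. For the Euler equations, intermittent convex integration gives $C_tH^s$ for $s<\frac12$ \cite{BMNV23}.

Singular data behave differently. After the forced example of \cite{ABC22}, nonunique Leray--Hopf solutions on $\RR^3$ were constructed in \cite{HWY25,HQSZ26}. They lie in all spaces $L^p_tL^q$ with $\frac2p+\frac3q>1$, $q\ge2$, and they draw their energy from a particular datum outside $L^3$.

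A solution that branches off a smooth one must instead receive energy from infinitely small scales. The obstruction is therefore the energy equality, and the Ladyzhenskaya--Prodi--Serrin line $\frac2p+\frac dq=1$ is not the relevant one. For Leray--Hopf solutions in three dimensions, the energy equality holds in $L^4_{t,x}$ \cite{Lio60}, for $\frac1p+\frac1q\le\frac12$, $q\ge4$ \cite{Shi74}, and for $\frac1p+\frac3q\le1$, $q\le4$ (see \cite{BY19}). Versions for distributional solutions are in \cite{Gal19,BC20}. We show that there is no other obstruction.

\subsection{Main results}

Throughout, $u_{\rm in}\in C^\infty(\TT^d)$ is divergence-free and $0\le f_0\in C_c^\infty(\TT^d\times\RR^d)$. As in \cite{Li26}, we let $(\bar u,\bar f)$ be a smooth solution with these data on some interval $[0,t_1]$, $0<t_1\le1$.

\begin{theo}[The uniqueness region]\label{thm:A}
Let $d\ge3$ and $1\le p,q\le\infty$.
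\begin{enumerate}[label=(\roman*)]
\item If
\begin{equation}\label{eq:region}
\frac1p+\frac1q\le\frac12\qquad\text{and}\qquad\frac1p+\frac3q\le1,
\end{equation}
then $(\bar u,\bar f)$ is the only weak solution on $[0,t_1]$ with data $(u_{\rm in},f_0)$ and $u\in L^p_tL^q$.
\item If \eqref{eq:region} fails, there are infinitely many weak solutions on $[0,1]$ with these data and $u\in L^p_tL^q$. They are pairwise distinct on $[0,t_1]$ and violate the energy inequality.
\end{enumerate}
\end{theo}

Part (i) adapts the energy criteria quoted above. The main contribution is (ii). The solutions can be taken arbitrarily close to the energy class.

\begin{theo}[Solutions just outside the energy class]\label{thm:B}
Let $d\ge3$, $q<3$, $r<4$ and $s<1$. There are infinitely many weak solutions on $[0,1]$ with data $(u_{\rm in},f_0)$, pairwise distinct on $[0,t_1]$, such that
\[
u\in C_tL^q\cap L^r_{t,x}\cap L^2_tH^s .
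\]
\end{theo}

Both theorems allow $f_0=0$. Thus the three-dimensional Navier--Stokes equations have nonzero solutions with zero datum in $C_tL^q$ for every $q<3$, whereas $C_tL^3$ is a uniqueness class \cite{FLT00,LM01}. The precise statement is Theorem~\ref{thm:main}. For $d\ge3$ it also recovers the class $L^p_tL^\infty\cap L^1_tW^{1,q}$ of \cite{Li26}.

The construction rests on the following result in the plane.

\begin{theo}[A long-lived planar flow]\label{thm:C}
There is $C$ such that, for every large integer $N$, the Navier--Stokes equations on $[1,\infty)\times\RR^2$ have a smooth solution $U$, with vorticity $\omega$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\omega(1)=\sum_{j=1}^{5N}a_j\frac1{4\pi}e^{-|y-z_j|^2/4}$ with $|a_j|,|z_j|\le N^C$;
\item $\omega$ is invariant under the rotation by $2\pi/N$, and $\int\omega\dd y=\int|y|^2\omega\dd y=0$;
\item $\|U(t)\|_{L^2}\ge1$ for $1\le t\le e^{\sqrt N}$.
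\end{enumerate}
\end{theo}

\subsection{Main ideas}

\paragraph{Tubes.} To approach $L^4_{t,x}$, energy must travel from small to large scales with a loss smaller than any power of the scale ratio. The flow of Theorem~\ref{thm:C} does this. We extend it to a thin tapered tube in $\RR^d$. Seen from far away, the tube acts through the stress $\iint V\otimes V$, which is close to a positive multiple of the projection onto its cross-section. For $d\ge3$ such projections span the symmetric matrices. Hence we need no description of the planar flow after the time $e^{\sqrt N}$.

Cancelling a stress by concentrated flows in finitely many directions is the basic idea of convex integration \cite{DLS13,DS17}. Letting viscosity remove these flows comes from \cite{CP25,CDP25}. The anisotropy of a time-integrated stress is also the quantity passed between scales in \cite{HQSZ26}.

\paragraph{Feedback.} A tube has to be started by a stress near its axis, and we have no stability estimate for it. We surround its axis by smaller tubes and adjust their thicknesses. They cancel, cell by cell, both the starting stress and the interaction of the large tube with the remainder. They have their own smaller tubes, and so on. Theorem~\ref{thm:C} makes the necessary number of tubes small enough. All thicknesses are found at once by Schauder's theorem. Small time delays trade integrability in time for integrability in space, and give the second line in \eqref{eq:region}.

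\paragraph{Rings and messengers.} Three concentric rings of $N$ vortices store an energy of order $N^2$ and dissipate only $O(N)$ each time their size doubles. To make them expand, we let fast dipoles carry angular momentum between them. The itinerary of the dipoles is selected by shooting in one parameter. Such messengers are familiar from noncollision singularities in celestial mechanics \cite{Ger91,Xia92}. To pass from point vortices to viscous ones we combine the approach of Gallay \cite{Ga11} with enhanced dissipation \cite{LWZ20,Ga18}.

\subsection{Further questions}

\begin{enumerate}
\item \emph{Two dimensions.} We do not prove Theorem~\ref{thm:A}(ii) for $d=2$. There the stress of our planar flow is isotropic, so it only changes the pressure.
\item \emph{Larger classes.} For $q<4$, Theorem~\ref{thm:A}(i) uses the condition $u\in L^1_tL^\infty$. Without it, do the Navier--Stokes equations in dimension $d\ge4$ have nonzero solutions with zero datum in $C_tL^q$ for all $q<4$?
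\item \emph{Rough data.} We have not extended the results to the rough data treated in \cite{Li26}.
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:main} states the main theorem and the properties of a single tube. Section~\ref{sec:tree} assembles the tubes into a solution. Section~\ref{sec:tube} builds the tube from Theorem~\ref{thm:C}. Section~\ref{sec:sharp} proves uniqueness. Theorem~\ref{thm:C} is proved in Appendices~\ref{app:visc} and~\ref{app:rings}.

\section{Weak solutions, main results and the tube}\label{sec:main}

\subsection{Notation}

We fix $\gamma\in(0,\frac1{80}]$. The large integer $N$ is chosen last, and
\[
\eps:=e^{-N^{1/4}} .
\]
Constants $C$, and those implicit in $\lesssim$ and $\approx$, do not depend on $N$. We write $X\la Y$ for $X\le N^CY$. Any fixed positive power of $\eps$ absorbs such a factor. The symbol $o(1)$ refers to $N\to\infty$.

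Points of space--time are $z=(t,x)$, with the parabolic norm $|z|=|x|+|t|^{1/2}$. Functions on $\TT^d$ are viewed as periodic functions on $\RR^d$. Let $\QQ=\mathrm{Id}-\nabla\Delta^{-1}\D$, and
\[
\cT F(t)=\int_{-\infty}^te^{(t-t')\Delta}\QQ F(t')\dd t',\qquad \cS R=\cT\D R ,
\]
where sources are extended by zero to negative times. On $\RR^d$ the kernel $O$ of $e^{t\Delta}\QQ$ satisfies the classical bounds
\begin{equation}\label{eq:oseen}
|\partial_t^i\nabla^jO(z)|\le C_{ij}|z|^{-d-2i-j}\qquad(t>0).
\end{equation}
On $\TT^d$, for $t\le1$, its $L^1$ norm is at most $C\log(2/t)$ and its $W^{1,1}$ norm is at most $Ct^{-1/2}$.

\subsection{Weak solutions}

\begin{defin}[{\cite[Definition~2.1]{Li26}}]\label{def:weak}
A weak solution on $[0,T]$ consists of a divergence-free $u\in L^2_{t,x}\cap L^1_tL^\infty$ and a bounded $f\ge0$ that vanishes for large $|v|$. The equations \eqref{eq:VNS}, with their initial data, are required to hold against smooth test functions vanishing near $t=T$. These are compactly supported in $v$ for the first equation and divergence-free for the second.
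\end{defin}

For a field $U\in L^1_tW^{1,\infty}$, let $f[U]$ be the push-forward of $f_0$ by the flow of $(v,U-v)$. It satisfies $0\le f[U]\le e^d\|f_0\|_{L^\infty}$, and the radius of its velocity support grows by at most $\|U\|_{L^1_tL^\infty}$. We need a version of the duality estimate of \cite[Lemma~6.5]{Li26}.

\begin{lem}[Kinetic duality]\label{lem:kin}
Let $\bar U$ be smooth. Let $f$ be a bounded weak solution of the kinetic equation with field $U\in L^1_tL^\infty$ and datum $f_0$, vanishing for large $|v|$. Put $H=\int(v-\bar U)(f-f[\bar U])\dd v$. Then, for $1\le r\le\infty$, smooth $\varphi$ and a.e.\ $t$,
\[
\Big|\int H(t)\cdot\varphi\dd x\Big|\le C\|\varphi\|_{W^{1,r'}}\int_0^t\|U-\bar U\|_{L^r}\dd t' ,
\]
where $C$ depends only on $\bar U$, $\|f\|_{L^\infty}$ and the velocity support of $f$. If $U=\bar U$, then $f=f[\bar U]$.
\end{lem}

\begin{proof}
Let $Z(t;t',\cdot)$ be the flow of $(v,\bar U-v)$, and let $\Psi(x,v)$ be smooth. Testing both kinetic equations with $\Psi\circ Z(t;t',\cdot)$ gives
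\[
\iint(f-f[\bar U])(t)\,\Psi=\int_0^t\!\!\iint f\,(U-\bar U)\cdot\nabla_v(\Psi\circ Z)\dd t' .
\]
This proves the last claim. Now take $\Psi=(v-\bar U(t,x))\cdot\varphi(x)$. On the support of $f$ we have $|\nabla_v(\Psi\circ Z)|\le C(|\varphi|+|\nabla\varphi|)\circ Z$. Since $Z$ has Jacobian $e^{-d(t-t')}$ and keeps velocities bounded, H\"older's inequality gives the estimate.
\end{proof}

\subsection{Main results}

\begin{theo}[Main theorem]\label{thm:main}
Let $d\ge3$, $0\le\mu<1$, $\sigma,\eta\in(0,1)$ and $0<t_0<t_1$. Let $\tilde u$ be smooth and divergence-free on $[0,1]\times\TT^d$, with $\tilde u=\bar u$ on $[0,t_0]$. There is a weak solution $(u,f)$ on $[0,1]$ such that:
\begin{enumerate}[label=(\arabic*)]
\item $u\in L^p_tL^q$ for all $p,q\in[1,\infty]$ with $\frac{2-\mu}p+\frac{2+\mu}q\ge1+\sigma$;
\item $(u,f)=(\bar u,\bar f)$ on $[0,t_0]$;
\item $\|u-\tilde u-\fint(u-\tilde u)\|_{L^1_tL^\infty}\le\eta$;
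\item $f$ is the unique bounded solution of the kinetic equation with field $u$; it is renormalized and belongs to $C_tL^s$ for all $s<\infty$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorems~\ref{thm:A}(ii) and~\ref{thm:B}]
Take $t_0=t_1/2$ and $\eta=\frac14$. Fix one admissible $\tilde u$ and a smooth, mean-free, divergence-free $\Psi$ supported in $t_0<t<t_1$, with $\|\Psi\|_{L^1_tL^2}=1$. Apply Theorem~\ref{thm:main} to $\tilde u+k\Psi$, $k\ge1$. By (3), the solutions are distinct on $[0,t_1]$ and their $L^1_tL^2$ norms tend to infinity. So all but finitely many violate the energy inequality.

If $\frac1p+\frac1q>\frac12$, choose $\mu=0$. If $\frac1p+\frac3q>1$, choose $\mu$ close to $1$. With $\sigma$ small, this proves Theorem~\ref{thm:A}(ii).

Since $|F[f,u]|\le C(1+|u|)$, maximal regularity gives
\begin{equation}\label{eq:MR}
u\in L^{2p}_tL^{2q}\quad\Longrightarrow\quad u\in L^p_tW^{1,q}\qquad(1<p,q<\infty).
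\end{equation}
Let $2<q_1<3$ and $3<r<4$. For $\mu$ close to $1$ and $\sigma$ small, $u\in L^\infty_tL^{q_1}\cap L^r_{t,x}$. Duhamel's formula gives $u\in C_tL^{q_1/2}$, hence $u\in C_tL^q$ for $q<q_1$. By \eqref{eq:MR}, $u\in L^{r/2}_tW^{1,r/2}$. Interpolation with $L^3_{t,x}$ gives $u\in L^2_tH^s$ with $s\to1$ as $r\to4$. This proves Theorem~\ref{thm:B}.
\end{proof}

For $\mu=0$ and small $\sigma$, (1) and \eqref{eq:MR} give the class $L^p_tL^\infty\cap L^1_tW^{1,q}$, for any given $p<2$ and $q<\infty$.

\subsection{The tube}

Write $x=(y,s)\in\RR^2\times\RR^{d-2}$, and let $\Pi$ be the projection onto the $y$-plane. Set
\[
c(s)=(1-|s|^2)_+,\qquad \mathcal A=\{t=0,\ y=0,\ |s|\le1\},\qquad B=\{|z|\le10\}.
\]
For a vector field $Y$ on $B$, let $\|Y\|=\sup_B(|Y|+|\nabla Y|+|\nabla^2Y|+|\partial_tY|)$, all these derivatives being continuous.

\begin{prop}[The tube]\label{prop:tube}
For large $N$ there is $\lambda\in(0,e^{-\sqrt N/2}]$ with the following property. Put
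\[
\rho(z)=\dist(z,\mathcal A)+\lambda c(s).
\]
For $\theta\in[1,2]$ and $\|Y\|\le\eps^{\gamma/20}$, there are a vector field $V$ and a symmetric matrix field $R$, supported in $B$, such that, with $S:=V\otimes V+Y\otimes V+V\otimes Y-R$:
\begin{enumerate}[label=(\roman*)]
\item $|\partial_t^i\nabla^jV|\la\rho^{-1-2i-j}$ for $2i+j\le2$, $\ |V|\la\eps\rho^{-3}$, and $|R|\la\rho^{-2}\min\{1,\lambda/\rho\}$;
\item $|V+\cS S|\la\eps/\rho$ on $\RR^{1+d}$;
\item $\|S\|_{L^1}\le C\eps$ and $\int S\dd z=\eps(\theta\Pi+o(1))$, uniformly in $\theta$ and $Y$;
\item $R$, $V$ and the derivatives in (i) are continuous in $(\theta,Y,z)$ where $\rho>0$.
\end{enumerate}
\end{prop}

Here $Y$ is the ambient velocity and $R$ is the stress that starts the tube. The proof is in Section~\ref{sec:tube}. The function $\rho$ is $2$-Lipschitz and $\rho\ge|y|+|t|^{1/2}$. Consequently
\begin{equation}\label{eq:riesz}
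\int_{\RR^{1+d}}|z-z'|^{j-d-2}\rho(z')^{-1-j}\dd z'\le C/\rho(z)\qquad(j=1,2).
\end{equation}
Indeed, $\rho(z')\approx\rho(z)$ for $|z-z'|\le\rho(z)/4$, and each larger dyadic shell $|z-z'|\approx\varsigma$ contributes $O(1/\varsigma)$.

\section{The tree of tubes: proof of Theorem~\ref{thm:main}}\label{sec:tree}

Choose $\gamma$ with $8\gamma\le\min\{\sigma,1-\mu,\frac1{10}\}$.

\subsection{Cells and delays}

A cube of side $r$ is the product of a time interval of length $r^2$ and a spatial cube of side $r$. Let
\[
\kappa(\varsigma)=\min\{\varsigma^{-\gamma},\eps^{-1}\}.
\]
Take the maximal dyadic cubes whose diameter is at most a quarter of the infimum of $\rho$ on them, and keep those that meet $\{\rho\le\eps^{1/10}\}$. On such a cube of side $\varsigma$ we have $\rho\approx\varsigma$. Divide it into dyadic cubes of side $r=r(\varsigma)\approx\varsigma/\kappa(\varsigma)$. These are the \emph{model cells}. They lie in $\{|z|\le2\}$, they cover $\{0<\rho\le\eps^{1/10}\}$, and on each of them
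\begin{equation}\label{eq:cell}
r\approx\rho/\kappa(\rho)\lesssim\eps^{\gamma/10}\rho .
\end{equation}

Fix orthogonal projections $\Pi_1,\dots,\Pi_J$ of rank two that span the symmetric matrices and whose sum is a multiple of $\mathrm{Id}$. This uses $d\ge3$. In an orthonormal frame, $2e_1\otimes e_1=\Pi_{12}+\Pi_{13}-\Pi_{23}$, so one may take all coordinate planes of finitely many frames.

A \emph{placement} of size $\ell$ and time $t_\tau$ is a map $\tau(t,x)=(t_\tau+\ell^2t,\,x_\tau+\ell\,\Omega x)$ with $\Omega$ orthogonal. Its box is $B_\tau=\tau(B)$. In a cell of side $r$ we put $J$ placements of size $c_0r$, with $\Omega\Pi\Omega^T=\Pi_1,\dots,\Pi_J$ and with $t_\tau$ the central time of the cell. For a small $c_0=c_0(d)$, we can give their boxes disjoint spatial projections and keep them in the middle half of the cell.

Next we delay the placements in the model cells. A \emph{type} $a$ consists of all placements whose cells have the same $\varsigma$ and the same time interval. Let $\ell_a$ be their size. The set $\{\rho\lesssim\varsigma\}$ has measure $O(\varsigma^4\min\{1,\varsigma/\lambda\})$. So for each $\varsigma$ there are $O(\kappa^2)$ types, and each has $O(\kappa^2r^{2-d}\min\{1,\varsigma/\lambda\})$ members. Split the type evenly into $n_a=\lfloor\max\{\varsigma,\lambda\}^{-\mu}\rfloor$ groups, and delay the $j$-th group by
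\[
j\lambda\ell_a^2,\qquad 0\le j<n_a .
\]
Since $n_a\lambda\le1$, the boxes stay in their cells. A group has at most $k_a\lesssim\kappa^2r^{2-d}\varsigma^\mu$ members. Using $\kappa\le\varsigma^{-\gamma}$ and $\varsigma\lesssim\eps^{1/10}$, we get for large $N$
\begin{equation}\label{eq:count}
n_a\le\ell_a^{-\mu},\qquad k_a\le\ell_a^{2-d+\mu-4\gamma},\qquad\sum_a\ell_a^{3\gamma}\le\tfrac12 .
\end{equation}

Divide $[t_0,1]$ into equal intervals $[T_j,T_{j+1}]$ of length $\approx\eps^{1+\gamma}$. Let $r_0\approx\eps$ be dyadic. Tile the slabs $[T_j,T_j+r_0^2]\times\RR^d$ by \emph{root cells} of side $r_0$, and fill them periodically with undelayed placements. We now iterate. Every placement $\tau$ obtained so far is called a \emph{tube}. The images under $\tau$ of the model cells are the \emph{cells of $\tau$}, and the images of their placements are the \emph{children} of $\tau$. We write $\tau\in Q$ for the $J$ tubes placed in a cell $Q$.

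Let $E_Q$ be $Q$ minus the cells of the tubes $\tau\in Q$, and let $E_0$ be the complement of the slabs. The measure covered by cells decreases geometrically with the generation. Hence $E_0$ and the sets $E_Q$ partition space--time up to a null set.

\subsection{The majorant}

Set
\[
\Phi(z)=\rho(z)^{-1}(1+|z|)^{-d}(1+|t|)^{-1/2},\qquad\Phi_\tau=\ell_\tau^{-1}\Phi\circ\tau^{-1},\qquad\Phi_*=\sum_\tau\Phi_\tau .
\]
Define $\Phi^\eps_*$ in the same way from $\Phi^\eps=\eps\Phi+\one_B\min\{\rho^{-1},\eps\rho^{-3}\}$.

\begin{lem}[Integrability]\label{lem:int}
On $[0,1]\times\TT^d$:
\begin{enumerate}[label=(\alph*)]
\item $\Phi_*\in L^p_tL^q$ whenever $\frac{2-\mu}p+\frac{2+\mu}q\ge1+8\gamma$;
\item $\|\Phi_*^\eps\|_{L^{p_0}_tL^\infty}\le\eps^{1/4}$, where $p_0=\frac2{2-\gamma}>1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) In this part constants may depend on $N$. Fix a slab and a sequence of types $a_1,\dots,a_k$. The corresponding tubes have a common size $\ell=L_k$, where $L_i=c_0r_0\ell_{a_1}\cdots\ell_{a_i}$. Group them into \emph{layers} according to their sequence of delays. By \eqref{eq:count} there are $n\le\ell^{-\mu}$ layers. Each consists of $m\le C\ell^{2-d+\mu-4\gamma}$ tubes per period, with disjoint boxes and a common time.

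The delay in generation $i$ is a multiple of $\lambda L_i^2$ and is at most $\lambda(L_{i-1}^2-L_i^2)$, because $n_a\ell_a^2\le1$. By telescoping, the times of distinct layers are at least $\lambda\ell^2$ apart.

The rim $\{t=0,\,y=0,\,|s|=1\}$ has codimension three in space, and $\rho$ is at least $\lambda/C$ times the distance to it. Our assumption implies $\frac2p+\frac3q>1$, so $\one_B\Phi\in L^p_tL^q$. The time intervals of the layers have bounded overlap. Hence the sum of the functions $\one_{B_\tau}\Phi_\tau$ has norm at most
\begin{equation}\label{eq:word}
Cn^{1/p}m^{1/q}\ell^{\frac2p+\frac dq-1}\le C\ell^{\frac{2-\mu}p+\frac{2+\mu}q-1-4\gamma}\le C\ell^{4\gamma}.
\end{equation}
Outside $B$ we have $\Phi\approx|z|^{-d-1}(1+|t|)^{-1/2}$. For a layer with time $t'$, interpolation between $q=1$ and $q=\infty$ gives
\begin{equation}\label{eq:layer}
\Big\|\sum\one_{B_\tau^c}\Phi_\tau(t)\Big\|_{L^q}\lesssim m^{1/q}\ell^{\frac dq-1}\big(1+|t-t'|/\ell^2\big)^{-1},
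\end{equation}
with a constant independent of $N$. The sum over the layers of the last factor has $L^p(0,1)$ norm at most $C(n\ell^2)^{1/p}\log(1/\ell)$, again by interpolation. So the tails obey \eqref{eq:word} up to a logarithm, and the total is at most $C\ell^{3\gamma}$. By \eqref{eq:count} this is summable over all sequences of types.

(b) Let $\nu=\frac2{p_0}-1=1-\gamma$. By $\rho\ge|t|^{1/2}$ and \eqref{eq:layer}, a layer contributes at most $C\eps^{\nu/2}\ell^\nu$. By \eqref{eq:count}, $\sum_an_a\ell_a^\nu\le\frac12$. There are $O(\eps^{-1-\gamma})$ slabs. So the total is at most $C\eps^{\nu/2}\eps^{-1-\gamma}r_0^\nu\le\eps^{1/4}$.
\end{proof}

On a cell $Q$, put $\varrho=\rho\circ\tau^{-1}$ on the boxes $B_\tau$, $\tau\in Q$, and $\varrho=1$ elsewhere. Then $\eps^{1/10}\le\varrho\le C$ on $E_Q$.

\begin{lem}[Local bound]\label{lem:local}
If $Q$ has side $r$, then $\Phi_*\la r^{-1}\varrho^{-1-\gamma}$ on $E_Q$. Moreover $\|\eps\Phi_*\one_{E_0}\|_{L^6_tL^\infty}\le\eps^{1/7}$.
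\end{lem}

\begin{proof}
In model coordinates, let $\Gamma(z)$ be the sum of $\Phi_\tau(z)$ over the children $\tau$ with $z\notin B_\tau$. Comparing each term with an integral over its cell,
\[
\Gamma(z)\lesssim\int_{\rm cells}\frac1{r'}\,(r'+|z-z'|)^{-d-1}(r'+|t-t'|^{1/2})^{-1}\dd z',\qquad r'=\frac{\rho(z')}{\kappa(\rho(z'))}.
\]
The region $|z-z'|\le\rho/4$, where $\rho=\rho(z)$, contributes $O(\rho^{-1}\kappa(\rho)\log(1/\eps))$. For the rest, note that $1/r'\le\kappa(|y'|)/|y'|$ and that $\varsigma^\gamma\kappa(\varsigma)$ is nondecreasing. So the integral of $1/r'$ over any spatial ball of radius $\varsigma$ is $O(\kappa(\varsigma)\varsigma^{d-1})$, and the shell $|z-z'|\approx\varsigma$ contributes $O(\kappa(\varsigma)/\varsigma)$. If $z\notin B$, then $|z-z'|\approx|z|$, and the spatial integral of $1/r'$ over the cells is $O(\eps^{(1-\gamma)/10})$. Therefore
\[
\Gamma\la\kappa(\rho)/\rho\quad\text{on }B,\qquad\Gamma\le\tfrac12\Phi\quad\text{outside }B .
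\]
By the second bound, outside $B_\tau$ the tube $\tau$ and all its descendants contribute at most $2\Phi_\tau$. Hence
\[
\Phi_*(z)\le2\Gamma_0(z)+\sum_{\tau:\,z\in B_\tau}\ell_\tau^{-1}(\Phi+2\Gamma)(\tau^{-1}z),
\]
where $\Gamma_0$ is the sum of the tails of the root tubes. By \eqref{eq:layer}, $\Gamma_0\lesssim\sum_jr_0/(r_0^2+|t-T_j|)$. Thus $\eps\Gamma_0\le C$ and $\|\eps\Gamma_0\|_{L^1_tL^\infty}\la\eps^{1-\gamma}$. This gives the bound on $E_0$.

Let $z\in E_Q$. Each ancestor of $Q$ has a cell containing $z$, and by \eqref{eq:cell} it contributes at most $N^C$ divided by the side of that cell. These sides increase geometrically from $r$. At most one tube $\tau\in Q$ has $z\in B_\tau$, and it contributes $\la r^{-1}\varrho^{-1-\gamma}$.
\end{proof}

\subsection{The fixed point}

\proofstep{Step 1: the ansatz}
By \cite[Lemma~2.7]{Li26}, we can add a smooth function of time to $\tilde u$ so that the resulting field $u_0$ satisfies
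\[
\partial_tu_0-\Delta u_0+\D(u_0\otimes u_0)+\nabla P_0=F[f[u_0],u_0]+\D R_0 ,
\]
with $R_0$ smooth and symmetric, and with $u_0=\bar u$ and $R_0=0$ on $[0,t_0]$. In the spirit of \cite{CL22}, we concentrate the stress in time. Let $R_*=r_0^{-2}\int_{T_j}^{T_{j+1}}R_0\dd t$ on the $j$-th slab, and $R_*=0$ on $E_0$. The time primitive of $R_0-R_*$ is $O(\eps)$ in every $C^k_x$. Hence
\begin{equation}\label{eq:Rstar}
|R_*|\le C\eps^{1+\gamma}r_0^{-2},\qquad\|\cS(R_0-R_*)\|_{L^\infty}\le C\eps .
\end{equation}

Given numbers $\theta_\tau\in[1,2]$, periodic in $\tau$, we define $V_\tau,R_\tau,S_\tau$ by induction on the generation. They are the fields of Proposition~\ref{prop:tube} with parameter $\theta_\tau$, transported by $\tau$ with the Navier--Stokes scaling. The ambient field is the sum of the $V_{\tau'}$ over the ancestors of $\tau$. By \eqref{eq:cell} and (i), its norm in the coordinates of $\tau$ is $\la\eps^{\gamma/10}$, so it is admissible. Two boxes are either nested or disjoint. So $\mathcal V=\sum V_\tau$ satisfies
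\[
|\mathcal V|\la\Phi_*^\eps\lesssim\Phi_*,\qquad\mathcal V\otimes\mathcal V=\sum_\tau(S_\tau+R_\tau).
\]

We look for $u=u_0+\mathcal V+w+b$. Let $\mathcal J_n$ be a spatial mollifier, and set
\begin{gather*}
f=f[u_0+\mathcal J_n(u-u_0)],\qquad h=F[f,u]-F[f[u_0],u_0],\\
G=u\otimes u-\mathcal V\otimes\mathcal V-u_0\otimes u_0+R_*+\sum_\tau R_\tau,\qquad\Sigma_Q=\one_{E_Q}G+\sum_{\tau\in Q}S_\tau .
\end{gather*}
The fluid equation, including $\D u=0$, follows from $u-u_0=\cT h-\cS(u\otimes u-u_0\otimes u_0+R_0)$. This identity holds if
\begin{equation}\label{eq:system}
w=-\sum_Q\Big(\sum_{\tau\in Q}V_\tau+\cS\Sigma_Q\Big),\qquad b=\cT h-\cS(\one_{E_0}G+R_0-R_*).
\end{equation}
Let $\mathcal K$ be the set of $(\theta,w,b)$ such that $w=b=0$ for $t\le t_0$ and
\[
\theta_\tau\in[1,2],\qquad|w|\le A\eps\Phi_*,\qquad\|b(t)\|_{L^\infty}\le\tfrac\eta4e^{K(t-1)} .
\]
The constants $A=N^C$ and $K$ are fixed in Steps 3 and 4. We use the product topology for $\theta$ and the $L^2_{t,x}$ topology for $w$ and $b$. Then $\mathcal K$ is closed and convex. Note that $\Phi_*\in L^3_{t,x}\cap L^1_tL^\infty$ by Lemma~\ref{lem:int}.

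\proofstep{Step 2: the stress in a cell}
Let $Q$ have side $r\lesssim\eps$. On $E_Q$, Lemma~\ref{lem:local}, \eqref{eq:cell} and Proposition~\ref{prop:tube}(i) give
\[
1+|u-\mathcal V|\la\eps r^{-1}\varrho^{-1-\gamma},\qquad|\mathcal V|\la r^{-1}\big(\eps^{\gamma/10}+\eps\varrho^{-3}\big).
\]
In model coordinates, $|R|\la\eps^2\kappa(\rho)^2\rho^{-2}$. This is clear if $\kappa=\eps^{-1}$. Otherwise $\rho\ge\eps^{1/\gamma}$, and then $\lambda/\rho\le\eps^2$ for large $N$. \emph{This is where the long lifetime in Theorem~\ref{thm:C} is essential.} It follows that $\sum|R_\tau|\la\eps^2r^{-2}\varrho^{-2-2\gamma}$ on $E_Q$. With \eqref{eq:Rstar} and $\varrho\ge\eps^{1/10}$, we obtain for large $N$
\begin{equation}\label{eq:G}
|G|\le\eps^{1+\gamma/20}r^{-2}\varrho^{-2}\quad\text{on }E_Q,\qquad\int_{E_Q}|G|=o(\eps r^d).
\end{equation}

Let $\ell=c_0r$, and let $\theta_Q\in[1,2]^J$ be the parameters of the tubes in $Q$. Fix a linear right inverse $\mathcal I$ of the map $\theta\mapsto\sum\theta_i\Pi_i$, and define
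\[
\hat\theta_Q=(\tfrac32,\dots,\tfrac32)-\mathcal I\Big(\frac1{\eps\ell^d}\int\Sigma_Q-\sum_i\theta_{Q,i}\Pi_i\Big).
\]
By \eqref{eq:G} and (iii), $\hat\theta_Q\in[1,2]^J$. Let $M_Q$ be the traceless part of $\int\Sigma_Q$. If $\hat\theta_Q=\theta_Q$, then $\int\Sigma_Q=\frac32\eps\ell^d\sum\Pi_i$, so $M_Q=0$.

\proofstep{Step 3: the remainder $w$}
Define
\[
\hat w=-\sum_Qg_Q,\qquad g_Q=\sum_{\tau\in Q}V_\tau+\cS\big(\Sigma_Q-|Q|^{-1}\one_QM_Q\big).
\]
Let $z_Q=(t_Q,x_Q)$ be the center of $Q$. For $|z-z_Q|\le Cr$, the bounds (ii), \eqref{eq:G} and \eqref{eq:riesz} give $|g_Q|\la\eps\sum_{\tau\in Q}\Phi_\tau$.

Farther away the $V_\tau$ vanish. The argument of $\cS$ is supported in $Q$ and has $L^1$ norm $O(\eps r^d)$. So $|g_Q|\lesssim\eps r^d|z-z_Q|^{-d-1}$, which we use for $|t-t_Q|\le2r^2$. For earlier times $g_Q=0$. For later times the kernel is smooth on $Q$. The integral of the argument is a multiple of $\mathrm{Id}$, which $\QQ\D$ annihilates. Subtracting the value of the kernel at $z_Q$ and using \eqref{eq:oseen}, we get $|g_Q|\lesssim\eps r^{d+1}|z-z_Q|^{-d-2}$.

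In all cases
\begin{equation}\label{eq:gQ}
|g_Q|\le A\eps\sum_{\tau\in Q}\Phi_\tau ,
\end{equation}
where $A=N^C$ is determined by Proposition~\ref{prop:tube} alone. With this choice, $|\hat w|\le A\eps\Phi_*$.

\proofstep{Step 4: the remainder $b$}
Let $\hat b$ be the right-hand side of the second equation in \eqref{eq:system}. By Lemma~\ref{lem:int}(b),
\begin{equation}\label{eq:small}
\|\mathcal V+w\|_{L^{p_0}_tL^\infty}=o(1).
\end{equation}
So $f$ and its velocity support are bounded independently of $N$, $K$ and $n$. Write $h=H-(u-u_0)\int f\dd v$, with $H$ as in Lemma~\ref{lem:kin} for $\bar U=u_0$. For $\cT H$ use that lemma with $r=\infty$ and the $W^{1,1}$ bound on the kernel. For the other term use the logarithmic $L^1$ bound and $p_0>1$. On $E_0$ we have $|G|\le C(|b|+|w|+|w|^2)$, and $w=o(1)$ there in $L^6_tL^\infty$ by Lemma~\ref{lem:local}. With \eqref{eq:Rstar}, this gives
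\[
\|\hat b(t)\|_{L^\infty}\le o(1)+C\int_0^t(t-t')^{-1/2}\|b(t')\|_{L^\infty}\dd t' .
\]
Choose $K$ large and then $N$ large. Since $\hat w$ and $\hat b$ vanish for $t\le t_0$, we get $(\hat\theta,\hat w,\hat b)\in\mathcal K$.

\proofstep{Step 5: conclusion}
For fixed $Q$, the function $\one_{E_Q}G$ is uniformly bounded on $\mathcal K$. The fields $V_\tau,R_\tau,S_\tau$ depend continuously on finitely many parameters. So each $\hat\theta_Q$ and $g_Q$ is continuous on $\mathcal K$, and by parabolic smoothing it has relatively compact range. By \eqref{eq:gQ}, the series for $\hat w$ converges in $L^2$ uniformly on $\mathcal K$. The map $\hat b$ is continuous because of the mollifier. It is compact because it is bounded and its sources are bounded in $L^{p_0}_tL^\infty$. The Schauder--Tychonoff theorem gives a fixed point. There $M_Q=0$ for all $Q$, so \eqref{eq:system} holds.

These bounds are uniform in $n$. Along a subsequence, the velocities converge in $L^2_{t,x}$ and the distribution functions converge weakly-$*$, with uniformly bounded supports. The limit $(u,f)$ solves \eqref{eq:VNS} weakly and satisfies $|u|\le C+N^C\Phi_*$. So it is a weak solution, and (1) follows from Lemma~\ref{lem:int}(a). Property (2) holds by construction, and (3) follows from \eqref{eq:small} and $|b|\le\eta/4$. Finally $u\in L^1_tW^{1,1}$ by \eqref{eq:MR}. So (4) follows from the DiPerna--Lions theory \cite{DPL89}, as stated in \cite[Lemma~3.6]{Li26}.
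\qed

\section{The tube: proof of Proposition~\ref{prop:tube}}\label{sec:tube}

Let $U=\nabla^\perp\psi$ be the flow of Theorem~\ref{thm:C}, and let $P$ be its pressure.

\proofstep{Step 1: decay}
Put $E(t)=\|U(t)\|_{L^2}^2$ and $m=\int_1^\infty E\dd t\ge\frac12e^{\sqrt N}$. The moments of $\omega(1)$ of order at most one vanish, so $|\hat U(1,k)|\la|k|$. Wiegner's theorem \cite{Wie87} then gives $E=O(t^{-2})$, so $m<\infty$. By Duhamel's formula, $|\hat U(t,k)|\le Cm|k|$. Fourier splitting \cite{Sch85} at $|k|^2=\frac3{2t}$ gives $\frac{\mathrm d}{\mathrm dt}(t^3E)\le Cm^2$. Hence
\begin{equation}\label{eq:decay}
E(t)\le Cm^2/t^2 .
\end{equation}

Nash's inequality gives $\|\omega\|_{L^1}+t\|\omega\|_{L^\infty}\la1$, so $|U|\le A_0t^{-1/2}$ with $A_0=N^C$. Suppose that $(\partial_t-\Delta+U\cdot\nabla)g=h$. Let $\varpi(y)=\varpi_0(y/(A_0\sqrt T))$, where $|\nabla\varpi_0|+|\Delta\varpi_0|\le C\varpi_0$. For $t\le T$, the integral $\int|g|\varpi$ grows at rate at most $C(tT)^{-1/2}$, apart from the source. Therefore
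\begin{equation}\label{eq:weight}
\int|g(T)|\varpi\lesssim\int|g(1)|\varpi+\int_1^T\!\!\int|h|\varpi .
\end{equation}
Apply this to $\omega$ with $\varpi_0=\exp(1+|y|^2)^{1/2}$. Also $\int_{t/2}^t\|\omega\|_{L^2}^2\le E(t/2)$. Local parabolic estimates at the scale $\sqrt t/A_0$ then give
\[
|\partial_t^i\nabla^j\omega|\la t^{-1-i-j/2}\min\big\{m/t,\ e^{-|y|/(A_0\sqrt t)}\big\}.
\]
For $t\le e^Nm$, the minimum is at most $e\min\{1,m/t\}\,e^{-|y|/(NA_0\sqrt t)}$.

Define $\lambda_\theta$ by $\lambda_\theta^2m\int c^2\dd s=2\theta\eps$, and let $\lambda=\lambda_1\le e^{-\sqrt N/2}$. Replace $U$ by $\lambda_\theta^{-1}U(t/\lambda_\theta^2,y/\lambda_\theta)$, and consider times $\lambda_\theta^2\le t\le1$. We write $g\in\cO_a$ if
\[
|\partial_t^i\nabla^jg|\la t^{-i-(a+j)/2}\min\{1,\eps/t\}\,(1+|y|/\sqrt t)^{-n}
\]
for each fixed $i,j,n$ and all large $N$. Only finitely many of these bounds will be used. We have shown that $\omega\in\cO_2$. Clearly $\cO_a\subset\cO_{a+1}$ and $\cO_a\cO_b\subset\cO_{a+b}$.

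If $g\in\cO_{a+2}$ has zero mean and is invariant under the rotation by $2\pi/N$, then it is orthogonal to the harmonic polynomials of degree less than $N$. The multipole expansion then gives $\Delta^{-1}g\in\cO_a$. Thus $\psi\in\cO_0$, $U\in\cO_1$ and $P\in\cO_2$. Since $\int\psi=\frac14\int|y|^2\omega=0$, also $\Xi:=\Delta^{-1}\psi\in\cO_{-2}$.

\proofstep{Step 2: cutoffs}
Let $\chi_0$ be a fixed smooth function of $t/\lambda_\theta^2$ that rises from $0$ to $1$ on $[\lambda_\theta^2,2\lambda_\theta^2]$. Let $\chi_1(t,|y|)$ be a smooth cutoff equal to $1$ for $t,|y|\le\frac12$ and supported in $t,|y|<1$. Put
\begin{gather*}
U^\flat=\chi_0\nabla^\perp(\chi_1\psi),\qquad P^\flat=\chi_0\chi_1P,\\
R^\flat=\chi_1\big[\dot\chi_0(\nabla\otimes\nabla^\perp+\nabla^\perp\otimes\nabla)\Xi+(\chi_0^2-\chi_0)U\otimes U\big]\in\cO_2 .
\end{gather*}
Let $\mathcal D_n=n+y\cdot\nabla+2t\partial_t$. Solve $(\partial_t-\Delta+U^\flat\cdot\nabla)W_0=\mathcal D_2P^\flat$ with zero datum at $t=\lambda_\theta^2$. The argument for \eqref{eq:weight}, with polynomial weights, bounds the weighted integrals of $|W_0(t)|$ by $N^C\min\{t,\eps\}\log(1/\eps)$. So $W_0\in\cO_0$, by local parabolic estimates. Put $W=\chi_1W_0$. We claim that
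\begin{equation}\label{eq:planar}
\begin{aligned}
(\partial_t-\Delta+U^\flat\cdot\nabla)U^\flat+\nabla P^\flat-\D R^\flat&\in\cO_1,\\
(\partial_t-\Delta+U^\flat\cdot\nabla)W-\mathcal D_2P^\flat&\in\cO_1 .
\end{aligned}
\end{equation}
Indeed, both expressions belong to $\cO_3$ and vanish for $t,|y|\le\frac12$. Outside that region the classes $\cO_a$ coincide.

\proofstep{Step 3: the tapered tube}
Write $Y=(Y_y,Y_s)$ and $\beta(s)=Y_y(0,0,s)$. For a planar function $g$ and $|s|<1$, let
\[
g^{[n]}(t,y,s)=c^{-n}g\Big(\frac t{c^2},\frac{y-t\beta(s)}c\Big),
\]
extended by zero. We define
\[
V=\big((U^\flat)^{[1]},\ W^{[1]}\nabla c\big),\qquad R=(R^\flat)^{[2]},
\]
where $R$ has only $yy$ entries. On their supports, $\lambda c\le\sqrt t\le c$ and $\rho\approx|y-t\beta|+\sqrt t\lesssim c$. The rules of differentiation are
\begin{gather*}
\nabla_yg^{[n]}=(\nabla g)^{[n+1]},\qquad(\partial_t+\beta\cdot\nabla_y)g^{[n]}=(\partial_tg)^{[n+2]},\\
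\nabla_sg^{[n]}=-(\mathcal D_ng)^{[n+1]}\nabla c-c^2\nabla\beta\cdot(t\nabla g)^{[n+1]} .
\end{gather*}
Say that a term has \emph{order} $(n,a)$ if it is a finite sum of bounded functions times functions $g^{[n]}$ with $g\in\cO_a$. Such a term is
\begin{equation}\label{eq:order}
\la c^{a-n}\rho^{-a}\min\{1,\eps c^2\rho^{-2}\}\,\sqrt t/\rho .
\end{equation}
The two components of $V$ have orders $(1,1)$ and $(1,0)$. A derivative in $s$ raises $n$ by one and does not change $a$. Since $\sqrt t\approx\lambda c$ on the support of $R$, we obtain (i). Property (iv) is clear from the construction.

\proofstep{Step 4: proof of (ii)}
Let $\mathcal F=(\partial_t-\Delta)V+\D S+\nabla(P^\flat)^{[2]}$. We claim that $|\mathcal F|\la\eps\rho^{-3}$. By \eqref{eq:planar}, the expression
\[
\big(\partial_t+\beta\cdot\nabla_y-\Delta_y+V_y\cdot\nabla_y\big)V-\D R+\nabla(P^\flat)^{[2]}
\]
has order $(3,1)$. Here $W$ cancels the term $(\mathcal D_2P^\flat)^{[3]}\nabla c$ of the pressure gradient, and $t\nabla P^\flat\in\cO_1$. The terms
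\[
\Delta_sV,\qquad\D_s(V\otimes V_s),\qquad Y_s\cdot\nabla_sV,\qquad V\cdot\nabla Y,\qquad V\D Y,\qquad Y\D V
\]
also have order $(3,1)$. By \eqref{eq:order}, all of these are $\la\eps\rho^{-3}$. The only remaining term is $(Y_y-\beta)\cdot\nabla_yV$. It is $O(\rho)$ times a term of order $(2,2)$, so it obeys the same bound. The rim of $\mathcal A$ has parabolic codimension five, so it carries no singular part of $\mathcal F$. This proves the claim.

Now
\[
V+\cS S=\cT\mathcal F+\nabla\Delta^{-1}\D V .
\]
The first term is $\la\eps/\rho$ by \eqref{eq:oseen} and \eqref{eq:riesz}. The divergence of $V$ has order $(2,0)$, so $|\D V|\la\eps\sqrt t\rho^{-3}$. Its integral over a spatial ball of radius $\varsigma$ is therefore $\la\eps\varsigma^{d-2}$. The dyadic argument for \eqref{eq:riesz}, with the kernel $|x|^{1-d}$, shows that the second term is $\la\eps/\rho$ as well.

\proofstep{Step 5: proof of (iii)}
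By \eqref{eq:decay} and $U\in\cO_1$, the cutoffs change $\iint|U|^2=\lambda_\theta^2m$ by $\la\eps^2+\lambda^2$. By rotational symmetry, $\iint U^\flat\otimes U^\flat$ is a multiple of the identity. Hence
\[
\int V_y\otimes V_y\dd z=\int c^2\dd s\iint U^\flat\otimes U^\flat=\eps(\theta+o(1))\Pi .
\]
The other terms of $S$ are $o(\eps)$ in $L^1$, because $\int|V||V_s|\la\eps^{3/2}$, $\int|Y||V|\la\eps^{1+\gamma/20}$ and $\int|R|\la\lambda^2$.
\qed

\section{Sharpness: proof of Theorem~\ref{thm:A}(i)}\label{sec:sharp}

The case $q=\infty$ is \cite[Theorem~1.2]{Li26}. If $q<4$, then $\|u\|_{L^4}^4\le\|u\|_{L^q}^q\|u\|_{L^\infty}^{4-q}$. This is integrable in time, by $u\in L^1_tL^\infty$ and $\frac1p+\frac3q\le1$. We may therefore assume that $4\le q<\infty$ and $\frac1p+\frac1q=\frac12$. Put $\vartheta=p/q\in(0,1]$. Note that $F=F[f,u]\in L^2_{t,x}$.

\proofstep{Step 1: the energy class}
Let $u_\ell$ be the mollification of $u$ at scale $\ell$, by a Schwartz kernel with compactly supported Fourier transform. Write $\delta_hu=u(\cdot+h)-u$, and
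\[
E_\ell=\|u_\ell\|_{L^\infty_tL^2}+\|\nabla u_\ell\|_{L^2_{t,x}},\qquad y(\ell)=\ell^{-1}\sup_{|h|\le\ell}\|\delta_hu\|_{L^2_{t,x}} .
\]
The energy balance of $u_\ell$ contains the flux $\iint r_\ell:\nabla u_\ell$, where $r_\ell=(u\otimes u)_\ell-u_\ell\otimes u_\ell$. As in \cite{CET94}, $r_\ell$ is an average of products $\delta_hu\otimes\delta_{h'}u$. We estimate $1-\vartheta$ powers of the increments in $L^2_{t,x}$, and $1+\vartheta$ powers in $L^p_tL^q$, where they tend to zero. By H\"older's and Bernstein's inequalities, with $\frac1a=1-\frac\vartheta2$,
\[
\|r_\ell\|_{L^a_tL^2}\le\epsilon_\ell\,(\ell y(\ell))^{1-\vartheta},\qquad\|\nabla u_\ell\|_{L^{2/\vartheta}_tL^2}\le C\ell^{\vartheta-1}E_\ell ,
\]
where $\epsilon_\ell$ is bounded and tends to zero with $\ell$. So the flux is at most $C\epsilon_\ell E_\ell\,y(\ell)^{1-\vartheta}$. It follows that $E_\ell\le C+Cy(\ell)^{1-\vartheta}$. Plancherel's theorem gives $y(\ell)\le C\sum_{j\ge0}2^{-j}E_{2^{-j}\ell}$.

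For $\delta>0$, the number $Y_\delta=\sup_{\ell\le1}y(\ell)/(1+\delta/\ell)$ is finite, since $u\in L^2_{t,x}$. The last two inequalities give
\[
Y_\delta\le C+CY_\delta^{1-\vartheta}\sum_{j\ge0}2^{-j\vartheta},
\]
with $C$ independent of $\delta$. Hence $y$ and $E_\ell$ are bounded, and the flux tends to zero. So $u\in L^\infty_tL^2\cap L^2_tH^1$, and $u$ satisfies the energy equality with force $F$.

\proofstep{Step 2: relative energy}
Let $w=u-\bar u$, and let $H$ be as in Lemma~\ref{lem:kin} with $\bar U=\bar u$. Then $F-F[\bar f,\bar u]=H-w\int f\dd v$. Test the equation of $u$ with $\bar u$ and combine it with the two energy equalities. Since $f\ge0$, we get for a.e.\ $t$
\[
\tfrac12\|w(t)\|_{L^2}^2+\int_0^t\|\nabla w\|_{L^2}^2\le C\int_0^t\|w\|_{L^2}^2+\int_0^t\!\!\int H\cdot w .
\]
By Lemma~\ref{lem:kin} with $r=2$, we have $\int H(t)\cdot w(t)\le C\|w(t)\|_{H^1}\int_0^t\|w\|_{L^2}$. Young's and Gronwall's inequalities give $w=0$. The same lemma then gives $f=\bar f$.
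\qed

\appendix

\section{Viscous vortices over long times}\label{app:visc}

The appendices have their own notation. We identify $\RR^2$ with $\mathbb C$. Let $K(y)=i/(2\pi\bar y)$ be the Biot--Savart kernel and $G(y)=\frac1{4\pi}e^{-|y|^2/4}$. Let $\alpha=N^M$, where $M$ is a large absolute constant. The exponents hidden in $\la$ do not depend on $M$.

Let $\omega$ be the Navier--Stokes vorticity with
\[
\omega(1)=\sum_{j=1}^{5N}a_jG(\cdot-z_j(1)),\qquad a_j=2\pi\alpha\gamma_j,\quad\gamma_j\in\{1,-1,-2\},
\]
and let $U=K*\omega$. The points $z_j(1)$ depend smoothly on a real parameter $s$. A prime denotes $\partial_s$.

\begin{lem}[Kirchhoff's law]\label{lem:visc}
For large $N$ there are centers $z_j(t)$, of class $C^1$ in $(t,s)$, which can be continued as long as
\begin{equation}\label{eq:sep}
t\le e^{2\sqrt N}\qquad\text{and}\qquad\min_{j\ne k}|z_j-z_k|\ge N^{-11}\sqrt{\alpha t}.
\end{equation}
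On that interval $\|U(t)\|_{L^2}\ge1$, and
\begin{equation}\label{eq:kirchhoff}
\dot z_j=i\alpha\sum_{k\ne j}\frac{\gamma_k}{\bar z_j-\bar z_k}+e_j,\qquad|e_j|\le t^{-1/2},\qquad|e_j'|\le t^{-1/2}D(t),
\end{equation}
where $D(t)=\sup_{1\le\tilde t\le t}\max_j|z_j'(\tilde t)|/\sqrt{\alpha\tilde t}$.
\end{lem}

\begin{proof}
\proofstep{Step 1: the linearized operator}
Let $X=L^2(G^{-1}\mathrm d\eta)$, and
\[
\cL=\Delta+\tfrac12\eta\cdot\nabla+1,\qquad\Lambda w=(K*G)\cdot\nabla w+(K*w)\cdot\nabla G .
\]
Let $X_1\subset X$ consist of the functions whose moments of order at most one vanish. It is the orthogonal sum of its radial part and a space $X_\perp$, with projections $P_r$ and $P_\perp$. We use three known facts.
\begin{itemize}
\item $\cL$ is self-adjoint with $\cL\le-1$ on $X_1$, and $\Lambda$ is skew-symmetric and vanishes on radial functions. Both operators preserve the splitting \cite[Section~2]{Ga18}.
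\item On $X_\perp$, the resolvent of $\cL-a\Lambda$ is $O(|a|^{-1/3})$ on the imaginary axis \cite{LWZ20}, \cite[Proposition~2.2]{Ga18}. By the Gearhart--Pr\"uss theorem in the form of \cite{Wei21}, $\|e^{\tau(\cL-a\Lambda)}\|_{X_\perp\to X_\perp}\le Ce^{-|a|^{1/3}\tau/C}$.
\item Suppose that $g$ has a single angular frequency $n\ge2$ and that $g/G$ is smooth, with all derivatives of polynomial growth. Then $\Lambda w=g$ has a solution of the same kind \cite[Section~3]{Ga11}.
\end{itemize}
Let $Y$ be the form domain of $\cL$, so that $\|\D g\|_{Y^*}\lesssim\|g\|_X$. With $J$ ranging over time intervals of length at most one, set
\[
\|w\|_*=\sup_\tau\|w\|_X+\sup_J\|G^{-1/2}w\|_{L^6(J;L^3)},\qquad[g]=\sup_J\|g\|_{L^3(J;Y^*)} .
\]
If $w(\tau)\in X_1$ solves $\partial_\tau w=(\cL-a_j\Lambda)w+g$, then
\begin{equation}\label{eq:linear}
\|w\|_*\lesssim\|w(0)\|_X+[g],\qquad\|P_\perp w\|_*\lesssim\|w(0)\|_X+\alpha^{-1/36}[g].
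\end{equation}
The first bound follows from the energy estimate and $\|G^{-1/2}w\|_{L^3}\lesssim\|w\|_X^{2/3}\|w\|_Y^{1/3}$. For the second we may take $w(0)=0$. Over a time $\alpha^{-1/4}$ the semigroup contracts $X_\perp$ by a factor $\frac12$, and the source adds at most $C\alpha^{-1/24}[g]$. So $\sup\|P_\perp w\|_X\lesssim\alpha^{-1/24}[g]$, and we interpolate again. We also have $[\D((K*w)\tilde w)]\lesssim\|w\|_*\|\tilde w\|_*$, since $\|K*w\|_{L^\infty}\lesssim\|w\|_{L^1\cap L^3}$.

\proofstep{Step 2: the decomposition}
Near the $j$-th vortex use the variables $\tau=\log t$ and $\eta=(y-z_j)/\sqrt t$. Let $\chi(\eta)$ be a radial cutoff, equal to $1$ for $|\eta|\le N$ and to $0$ for $|\eta|\ge2N$. We define $z_j$ and $\omega_j=t^{-1}\Omega_j(\tau,\eta)$, where $\Omega_j=a_jG+w_j$, by $w_j(0)=0$ and
\begin{equation}\label{eq:Omega}
\partial_\tau\Omega_j+\D\big((K*\Omega_j+\chi b_j)\Omega_j\big)=\cL\Omega_j,\qquad\int\chi b_j\Omega_j=0,\qquad b_j:=\sqrt t\,(U-K*\omega_j-\dot z_j).
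\end{equation}
Given the smooth field $U$, this is a semilinear parabolic equation coupled to an ODE for $z_j$. It is locally well posed, with $C^1$ dependence on $s$. The integral condition keeps $w_j$ in $X_1$. We argue by continuity, assuming \eqref{eq:sep} and $\|w\|_*:=\max_j\|w_j\|_*\le\alpha^{1/100}$.

By parabolic regularity, every fixed Sobolev norm of $\omega$ and $\Omega_j$ is then bounded by a power of $\alpha$. By the Gaussian weight and interpolation, these norms of $\Omega_j$ on $\{|\eta|\ge N\}$ are at most $e^{-N^2/C}$. The remainder $\omega_0=\omega-\sum\omega_j$ has zero datum and solves
\[
\partial_t\omega_0+\D(U\omega_0+g_0)=\Delta\omega_0,\qquad g_0=\sum_j(1-\chi)\,t^{-1/2}b_j\,\omega_j .
\]
The $L^3$ energy estimate, and the heat equation satisfied by $K*\omega_0$, give
\begin{equation}\label{eq:dust}
\|\omega_0(t)\|_{L^3}\lesssim\|g_0\|_{L^2(1,t;L^3)},\qquad\|K*\omega_0(t)\|_{L^3}\lesssim\|U\omega_0+g_0\|_{L^1(1,t;L^3)} .
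\end{equation}
All powers of $t$ and $\alpha$ are at most $e^{C\sqrt N}$. Interpolating once more, $\|K*\omega_0\|_{W^{1,\infty}}\le e^{-N^2/C}$.

\proofstep{Step 3: the bound on $w$}
On $|\eta|\le2N$ we use the norm $\|b\|_\sharp=\sup_\tau\|b\|_{L^2}+\sup_J\|b\|_{L^6(J;L^\infty)}$. By \eqref{eq:sep}, the other centers are at distance at least $N^{-11}\sqrt\alpha$ in the variable $\eta$. Expand their point-vortex field at $\eta=0$. Let $B_j$ be the sum of the terms of degree one and two. Its coefficients and their $\tau$-derivatives are $\la1$, and the Taylor remainder is $\la\alpha^{-1}$. Since $w_k\in X_1$, the field of $w_k$, $k\ne j$, is $\la\alpha^{-3/2}\|w\|_*$. Hence
\[
b_j=B_j+\tilde b_j,\qquad\|\tilde b_j+\sqrt t\,e_j\|_\sharp\la\alpha^{-1}(1+\|w\|_*).
\]
The components of $B_j$ are harmonic and vanish at $0$, so $\int\chi B_jG=0$. The integral condition in \eqref{eq:Omega} now gives
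\begin{equation}\label{eq:btilde}
\sup\sqrt t\,|e_j|+\|\tilde b_j\|_\sharp\la\alpha^{-1}(1+\|w\|_*).
\end{equation}

The function $B_j\cdot\nabla G$ has angular frequencies $2$ and $3$. Let $\Lambda w_j^0=-B_j\cdot\nabla G$, with $w_j^0$ in a fixed finite-dimensional subspace of $X_\perp$. Dropping the index,
\begin{equation}\label{eq:wtilde}
(\partial_\tau-\cL+a\Lambda)(w-w^0)=(\cL-\partial_\tau)w^0-\D\big[(K*w)w+\chi bw+a(\chi b-B)G\big].
\end{equation}
By \eqref{eq:btilde}, the right-hand side has norm $[\,\cdot\,]\la(1+\|w\|_*)^2$. A divergence-free field has no flux through circles, and the velocity of a radial vorticity is azimuthal. So the radial part of the right-hand side is $-P_r\D[(K*P_\perp w+\chi b)P_\perp w]$. By \eqref{eq:linear},
\[
\|P_\perp w\|_*\la1+\alpha^{-1/36}(1+\|w\|_*)^2\la1,\qquad\|P_rw\|_*\la(1+\|P_\perp w\|_*)^2\la1 .
\]
For $M$ large this closes the continuity argument, and \eqref{eq:btilde} gives $|e_j|\le t^{-1/2}$. Testing $\omega$ with $\chi((y-z_1)/\sqrt t)$ gives $\|U\|_{L^2}\gtrsim\alpha$.

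\proofstep{Step 4: the derivative}
The function $\omega_0'$ satisfies \eqref{eq:dust} with $g_0'+U'\omega_0$ in place of $g_0$. Each term of this source contains $\omega_0$, or the restriction of $\Omega_j$, $\nabla\Omega_j$ or $w_j'$ to $|\eta|\ge N$. The quantities $U'$ and $\dot z_j'$ are controlled, up to a factor $e^{C\sqrt N}$, by $D$, $\|w'\|_*$ and $\sup\|K*\omega_0'\|_{L^\infty}$. Absorbing the last of these, we get
\[
\sup\|K*\omega_0'\|_{L^\infty}\le e^{-N}(D+\|w'\|_*).
\]
We have $|z_k'|/\sqrt t\le\sqrt\alpha D$, and each derivative of the field of another vortex gains a factor $N^{11}\alpha^{-1/2}$. Differentiating the expansion of Step~3 and the integral condition therefore gives
\[
|B_j'|\la D,\qquad|\partial_\tau B_j'|+\alpha\sqrt t\,|e_j'|+\alpha\|\tilde b_j'\|_\sharp\la D+\|w'\|_* .
\]
Now differentiate \eqref{eq:wtilde} and its radial part, and apply \eqref{eq:linear}:
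\[
\|P_\perp w'\|_*\la D+\alpha^{-1/36}\|w'\|_*,\qquad\|P_rw'\|_*\la D+\|P_\perp w'\|_*+\alpha^{-1}\|w'\|_* .
\]
For $M$ large, $\|w'\|_*\la D$, and hence $|e_j'|\le t^{-1/2}D$.
\end{proof}

\section{Rings and messengers: proof of Theorem~\ref{thm:C}}\label{app:rings}

\subsection{Scattering of a dipole}

Consider point vortices $z_0,z_+,z_-$ of strengths $\Gamma\in\{1,-2\}$, $1$ and $-1$, moving by \eqref{eq:kirchhoff} with $\alpha=1$ and $e_j=0$. Put
\[
c=\tfrac12(z_++z_-),\qquad\xi=z_+-z_-=i|\xi|e^{i\phi},\qquad\zeta=c-z_0 .
\]
A free dipole moves with velocity $e^{i\phi}/|\xi|$. The \emph{impact parameter} $h$ of an incoming dipole is the limit of $-2\,\mathrm{sgn}(\Gamma)\,\zeta\cdot\xi/|\xi|^2$ as $t\to-\infty$. The three-vortex problem is classically integrable \cite{Are79}. We need the following consequence.

\begin{lem}\label{lem:scatter}
For $h>0$ the dipole returns to infinity without collision, and $\xi(+\infty)=e^{i\Theta(h)}\xi(-\infty)$ with $\Theta$ smooth. There is an interval $[h_1,h_2]\subset(0,\infty)$ on which $\mathrm d\Theta/\mathrm dh\ne0$ and $\Theta$ varies by $4\pi$.
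\end{lem}

\begin{proof}
By reflection and scaling, we may assume $\Gamma\in\{1,2\}$ and $|\xi(-\infty)|=1$. Let $\nu=1/\Gamma$, $\delta=|\xi|$, $a=|z_+-z_0|$ and $b=|z_--z_0|$. Conservation of the energy and of $\Gamma(b^2-a^2)+\delta^2$ gives
\[
a=b\delta^\nu,\qquad b^2-a^2=Q:=h+\nu(1-\delta^2).
\]
Thus $\delta<1$. Put $\varsigma=(1+\delta^{2\nu})/(1-\delta^{2\nu})$, so that $a^2+b^2=\varsigma Q$. By Heron's formula, sixteen times the squared area of the triangle is
\[
H=\big((a+b)^2-\delta^2\big)\big(\delta^2-(b-a)^2\big)=2\delta^2\varsigma Q-Q^2-\delta^4 .
\]
The first factor is positive, since $1-\delta^{2\nu}\le\nu\delta^{2\nu-2}(1-\delta^2)$ implies $a\ge\delta$. The function $(b-a)^2=Q(1-\delta^\nu)/(1+\delta^\nu)$ decreases in $\delta$. So $H$ has a single zero $\delta_*\in(0,1)$, which is simple, also for $h=0$.

The equations of motion give
\[
|\dot\delta|=\frac{\Gamma Q\sqrt H}{2a^2b^2\delta},\qquad\dot\phi=\frac{\Gamma Q(\delta^2\varsigma-Q)}{2a^2b^2\delta^2}.
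\]
Hence $\delta$ decreases from $1$ to $\delta_*$ and returns to $1$, and
\[
\Theta(h)=2\int_{\delta_*}^1\frac{\delta^2\varsigma-Q}{\delta\sqrt H}\dd\delta .
\]
Split the integral at a fixed $\delta_0$ close to $1$. The part over $[\delta_*,\delta_0]$ is smooth up to $h=0$. On $[\delta_0,1]$ the integrand is positive for small $h$, and its $h$-derivative is
\[
-\delta^{-1}\big[H^{-1/2}+(\delta^2\varsigma-Q)^2H^{-3/2}\big]<0 .
\]
For $h=0$ we have $H\to3$ and $\varsigma\approx(1-\delta)^{-1}$ as $\delta\to1$. By Fatou's lemma, $\Theta\to+\infty$ and $\mathrm d\Theta/\mathrm dh\to-\infty$ as $h\downarrow0$.
\end{proof}

\subsection{One flight}

We take five vortices $z_1,z_2,z_3,z_+,z_-$ of strengths $1,-2,1,1,-1$, together with their rotations by multiples of $2\pi/N$. This symmetry is preserved. The first three vortices generate \emph{rings} of radii $r_j=|z_j|$. Put $L=r_1$.

Let $I$ be a compact interval of parameters such that \eqref{eq:sep} holds up to a time $t_0$. We say that $(I,t_0)$ is \emph{ready at ring $j$} if, at time $t_0$, for a vortex $z_j$ of that ring and all $s\in I$:
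\begin{enumerate}[label=(R\arabic*)]
\item $\big|c-z_j-N^6|\xi|e^{i\phi}\big|\le\frac1{10}N^6|\xi|$;
\item $\phi'\ne0$, the length of $\phi(I)$ lies in $[3\pi,5\pi]$, $|\xi'|\le2|\xi||\phi'|$, and $D\le N^{-3}|\phi'|$.
\end{enumerate}
We call it \emph{balanced} if $t_0\le2e^{\sqrt N}$ and, on $I$,
\begin{equation}\label{eq:balanced}
|r_j^2/L^2-j|\le\tfrac1{10}\quad(j=1,2,3),\qquad\tfrac1{10}\le N^{10}|\xi|/L\le10,\qquad C_0^{-1}\le\alpha t_0/L^2\le C_0 .
\end{equation}
The absolute constant $C_0$ is chosen below. By (R2) and \eqref{eq:balanced}, all positions at time $t_0$ vary by $O(N^{-3}L)$ over $I$. We write $z\wedge w=\mathrm{Im}(\bar zw)$.

\begin{lem}\label{lem:flight}
Let $(I,t_0)$ be balanced and ready at ring $j$. Choose $k$ with $|k-j|=1$, and a sign $\pm$. There are $I_2\subset I$ and $t_2$ such that $(I_2,t_2)$ is ready at ring $k$. On $I_2$, with $\Delta$ denoting the change from $t_0$ to $t_2$:
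\begin{enumerate}[label=(\alph*)]
\item $t_2-t_0\approx L|\xi|/\alpha$, with constants independent of $C_0$;
\item $z_j\wedge e^{i\phi(t_0)}$ and $z_k\wedge e^{i\phi(t_0)}$ both equal $(\pm\frac12+o(1))L$;
\item $\gamma_k\Delta(r_k^2)=2|\xi|\,z_k\wedge\Delta e^{i\phi}+o(L|\xi|)$, and $\Delta(r_l^2)=o(L|\xi|)$ for $l\ne k$.
\end{enumerate}
\end{lem}

\begin{proof}
\proofstep{Step 1: the equations}
Fix one parameter in $I$. Consider the segment from $z_j$ across the annulus between the two rings whose direction $e$ satisfies $z_j\wedge e=\pm L/2$. It meets both circles transversally. Let $z_k$ be the vortex of ring $k$ nearest to its end, and let $\phi_0$ be the direction from $z_j$ to $z_k$. Let $I_1\subset I$ be an interval on which $\phi(t_0)$ runs over $[\phi_0-N^{-2},\phi_0+N^{-2}]$ modulo $2\pi$.

Rescale space and time so that $\alpha=1$ and $|\xi(t_0)|=1+O(N^{-2})$ on $I_1$. Then $L\approx N^{10}$, and neighbors in a ring are $\approx N^9$ apart. For $M$ large, the errors in \eqref{eq:kirchhoff} are $O(N^{-100})$ and $O(N^{-100}D)$. They are negligible in every estimate below, and we omit them.

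Let $x=(z_1,z_2,z_3,c)$. Let $g$ be $N^{-8}$ plus the inverse of the distance from $c$ to the nearest ring vortex. While $g$ is small and $|\xi|\approx1$,
\begin{equation}\label{eq:far}
\begin{aligned}
&\dot x=(0,0,0,-i/\bar\xi)+O(g),&&\dot\xi=O(g^2),\\
&\dot x'=(0,0,0,i\bar\xi'/\bar\xi^2)+O\big(g^2(|x'|+|\xi'|)\big),\qquad&&\dot\xi'=O\big(g^3|x'|+g^2|\xi'|\big).
\end{aligned}
\end{equation}
Moreover $\dot r_l=O(g^2)$. Indeed, a ring induces no radial velocity on itself, and an exponentially small one on the other rings.

\proofstep{Step 2: the flight}
Let $t_1(s)$ be the first time at which $(z_k-c)\cdot e^{i\phi_0}=N^6$. We use a continuity argument. By (R1) and transversality, the dipole stays at distance $\gtrsim N^6+t-t_0$ from $z_j$, at distance $\gtrsim N^6+t_1-t$ from $z_k$, and at distance $\gtrsim N^9$ from all other vortices. Thus $t_1-t_0\approx N^{10}$, $\int g\lesssim N^2$, $\int g^2\lesssim N^{-6}$ and $\int g^3\lesssim N^{-12}$. By \eqref{eq:far}, $\xi$ changes by $O(N^{-6})$, and the path deviates from a straight line by $O(N^4)$. This closes the argument.

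Put $\zeta=c-z_k$ and $h(s)=-2\,\mathrm{sgn}(\gamma_k)\,\zeta\cdot\xi/|\xi|^2$ at $t=t_1(s)$. At the two ends of $I_1$, $h$ has opposite signs and size $\approx N^8$. So some interval $I_2\subset I_1$ is mapped by $h$ onto $[h_1,h_2]$.

Normalize the derivative at a given parameter by $\phi'(t_0)=1$. By (R2), initially $|x'|\lesssim N^7$ and $|\xi'|\le2$. Then \eqref{eq:far} gives, up to time $t_1$,
\[
\xi'=\xi'(t_0)+O(N^{-2}),\qquad\zeta'=(t-t_0)\big(e^{i\phi}/|\xi|\big)'(t_0)+O(N^8),\qquad|x'|+|t_1'|\lesssim N^{10}.
\]
At time $t_1$, the component of $\zeta'$ along $\xi$ is therefore $\approx N^{10}$. On $I_2$ the other contributions to $h'$ are $O(N^6)$, so $|h'|\approx N^{10}$. We may thus take $h$ as the parameter on $I_2$. With this choice,
\begin{equation}\label{eq:entry}
|x'|+|t_1'|+N^{10}|\xi'|+N^{10}D\lesssim1\qquad\text{at }t=t_1 .
\end{equation}
Let $t_2=t_1(s_1)+2N^6$ for a fixed $s_1\in I_2$. Properties (a) and (b) follow.

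\proofstep{Step 3: the encounter}
While $|\zeta|\lesssim N^6$, the vortices other than $z_k,z_+,z_-$ change $\dot\zeta$ by $O(N^{-16}|\zeta|)$ and $\dot\xi$ by $O(N^{-16})$. So the two invariants used in Lemma~\ref{lem:scatter} change by $o(1)$ on $[t_1,t_2]$. By \eqref{eq:far}, $\xi$ changes by $O(1/R)$ on each leg $|\zeta|\ge R$, where $R$ is a large constant.

Take any sequence $N\to\infty$ and any parameters in $I_2$. Put the origin of time at the first passage through $|\zeta|=R$. Along a subsequence, $(\zeta,\xi)$ converges locally uniformly to an orbit of Lemma~\ref{lem:scatter}, whose impact parameter is the limit of $h$. Hence, uniformly on $I_2$, the mutual distances are $\gtrsim1$, so \eqref{eq:sep} holds, and
\[
\xi(t_2)=e^{i\Theta(h)}\xi(t_0)+o(1),\qquad\zeta(t_2)=N^6\big(e^{i\phi(t_2)}+o(1)\big).
\]

We turn to the derivative. On both legs $g\approx1/|t|$ for large $|t|$. On the incoming leg, $m(t)=|x'|+2|t||\xi'|$ satisfies $\dot m\le Ct^{-2}m$, by \eqref{eq:far}. With \eqref{eq:entry} this gives $|x'|\lesssim1$ and $|\xi'|\lesssim t^{-2}+N^{-10}$. The derivatives of the two invariants also change by $o(1)$ on this leg. So $(\zeta',\xi')$ converges along a subsequence to a solution of the linearized three-vortex system. For this solution the variation of $h$ is $1$, and $\xi'(-\infty)=0$.

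The solutions of the linearized system are spanned by the variations of $h$, of the time origin, of the orientation and of the scale. The last two are excluded by $\xi'(-\infty)=0$. Hence $\xi'(+\infty)=i\frac{\mathrm d\Theta}{\mathrm dh}\xi(+\infty)$.

On the outgoing leg, $m(t)=\max\{|x'|/(2t),|\xi'|\}$ satisfies $\dot m\le Ct^{-2}m$. So $|x'|\lesssim t$ and $|\dot\xi'|\lesssim t^{-2}$. We conclude that
\[
\xi'(t_2)=i\frac{\mathrm d\Theta}{\mathrm dh}\xi(t_2)+o(1),\qquad D(t_2)\lesssim N^{-4}.
\]
This proves (R1) and (R2) at time $t_2$.

Finally, during the flight the radii change by $O(\int g^2)=o(1)$. On $[t_1,t_2]$ we have $\frac{\mathrm d}{\mathrm dt}(\gamma_kz_k+\xi)=O(N^{-8})$, and $\dot z_l=O(N^{-8})$ for the other rings. Since $z_k\cdot\xi=-|\xi|\,z_k\wedge e^{i\phi}$, this gives (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\proofstep{Step 1: the data}
At $t=1$, for $s\in[0,3\pi]$ and $L=\sqrt\alpha$, take
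\[
z_1=L,\qquad z_2=\sqrt2L,\qquad\xi=iN^{-10}Le^{is},\qquad c=z_2+N^{-4}Le^{is}.
\]
Choose $z_3>0$ so that $\sum\gamma_j|z_j|^2=0$. Then (i) and (ii) of Theorem~\ref{thm:C} hold for every $s$, since the integrals in (ii) are conserved. The family is balanced and ready at ring $2$.

\proofstep{Step 2: the itinerary}
We apply Lemma~\ref{lem:flight} repeatedly. We choose the sign $-$ when leaving ring $2$, and the sign $+$ when leaving ring $1$ or $3$. By (b) and (c), an excursion $2\to k\to2$ increases $r_k^2$ by $(2+o(1))L|\xi|$. It changes $r_{4-k}^2$ by $o(L|\xi|)$ and $r_2^2$ by $O(L|\xi|)$. So it increases $r_1^2+r_3^2$ by an amount comparable to $\alpha$ times its duration. This propagates the last condition in \eqref{eq:balanced}, for a suitable $C_0$. It also shows that the time $e^{\sqrt N}$ is reached after at most $N^{11}$ flights, provided that the other two conditions persist.

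Set
\[
Z=\tfrac N2\log(r_3/r_1)+\tfrac12\log(r_1^3r_2^4r_3),
\]
and let $Z_0$ be its initial value for $s=0$. An excursion to ring $1$ lowers $Z$ by $\approx N^{-9}$, and an excursion to ring $3$ raises it by $\approx N^{-9}$. At a ready time, $Z$ varies by $O(N^{-2})$ over the current interval of parameters. We go to ring $1$ if $Z\ge Z_0$ at the midpoint of this interval, and to ring $3$ otherwise. Then $|Z-Z_0|\le1$ throughout.

\proofstep{Step 3: the family stays balanced}
The quantities $\mathcal H=-\sum_{j<k}\gamma_j\gamma_k\log|z_j-z_k|$ and $\sum\gamma_j|z_j|^2$, summed over all $5N$ vortices, change only through the errors $e_j$. Over $N^{11}$ flights they change by $o(1)$ and $o(L^2)$ respectively. In particular
\[
r_1^2-2r_2^2+r_3^2=o(L^2).
\]
Since $\log r_j=O(\sqrt N)$, the bound on $Z$ gives $r_3^2/r_1^2=3+o(1)$. So the first condition in \eqref{eq:balanced} holds with room to spare.

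At a ready time, the interaction energy of a dipole with all other vortices is $O(N^{-6})$. Summing over the rings with $\prod_l(z-e^{2\pi il/N}w)=z^N-w^N$, we find
\[
\frac{\mathcal H}N=\log|\xi|+N(2\log r_2+\log r_3)-\frac{N-1}2\log(r_1r_2^4r_3)-3\log N+o(1).
\]
The right-hand side equals $\log(|\xi|/L)+Z-3\log N+o(1)$. Hence $|\log(N^{10}|\xi|/L)|\le1+o(1)$, which gives the second condition.

The induction therefore continues beyond the time $e^{\sqrt N}$. For any parameter in the last interval, \eqref{eq:sep} holds on $[1,e^{\sqrt N}]$, and Lemma~\ref{lem:visc} gives (iii).
\qed

\end{document}
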